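\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\II}{\mathcal I}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\corank}{\operatorname{corank}}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\title[Random Toeplitz and Hankel Matrices]{Time-Inhomogeneous Random Walks and the Singularity of Random Toeplitz and Hankel Matrices}
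\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $n\times n$ Toeplitz, symmetric Toeplitz, or Hankel matrix whose free entries are independent copies of a nonconstant random integer, such as a random sign, is singular with probability $O(n^{-1/12})$. We deduce this from a universality theorem for the rank of a random Hankel matrix over a finite field of odd order, which proves a conjecture of Elkies for square matrices over prime fields of odd order. The proof treats the matrix as the endpoint of a time-inhomogeneous random walk whose steps lie in proper subgroups, and shows that the rank behaves as though the walk were uniform on the cosets of these subgroups.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers a question about random matrices with constant diagonals by studying a random walk on a finite group.

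Let $\xi_1,\xi_2,\dots$ be independent random variables. The associated $n\times n$ \textit{Hankel}, \textit{Toeplitz}, and \textit{symmetric Toeplitz} matrices are
\[
(\xi_{i+j-1})_{i,j=1}^n,\qquad (\xi_{n+i-j})_{i,j=1}^n,\qquad (\xi_{1+|i-j|})_{i,j=1}^n .
\]
The first two differ only in the order of their columns. The study of the spectra of such matrices was proposed by Bai \cite{Bai99}; see \cite{BDJ06,SV11} for the limiting spectral distributions. A more basic question is whether they are invertible with high probability when the $\xi_i$ are random signs.

For matrices with independent entries, the corresponding statement is a theorem of Koml\'os \cite{Kom67}. For symmetric matrices it is due to Costello, Tao, and Vu \cite{CTV06}. Both proofs reveal one row at a time and rely on the many new random entries in each row. A new row of a Toeplitz matrix contains only one new entry. Circulant matrices share this difficulty, but they can be diagonalized explicitly (see \cite{Mec09}), and Toeplitz matrices cannot. To our knowledge, it has remained open whether the singularity probability of any of the three models tends to zero for random signs. Our first main result shows that it does:

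\begin{theorem}\label{thm:intro-singular}
Let $\xi_1,\xi_2,\dots$ be independent copies of a nonconstant integer-valued random variable $\xi$. Let $M_n$ be the associated $n\times n$ Hankel, Toeplitz, or symmetric Toeplitz matrix. There is a constant $C_\xi$, depending only on the law of $\xi$, such that
\[
\PP[\det M_n=0]\le C_\xi\, n^{-1/12}.
\]
\end{theorem}

We prove this by reducing modulo a large prime, as M\'esz\'aros \cite{Mes20} and Huang \cite{Hua21} did for adjacency matrices of random regular graphs. For that we need the distribution of the rank over a finite field $\F_q$. When the entries are uniform, a count of Daykin \cite{Day60} shows that the corank of a Hankel matrix converges in distribution to the law $\lambda_q$ given by
\[
\lambda_q(0)=1-q^{-1},\qquad \lambda_q(k)=(q^2-1)q^{-2k-1}\quad(k\ge1).
\]
In particular, the matrix is singular with probability $1/q$.

Elkies \cite{Elk02} considered entries drawn from a nonuniform distribution $\mu$. He proved that the singularity probability still tends to $1/q$ if the Fourier transform of $\mu$ satisfies $\sum_\chi|\widehat\mu(\chi)|<\sqrt q$. He conjectured that this hypothesis can be dropped, even when the entries have different distributions, once degenerate measures such as point masses and measures supported on a multiple of a proper subfield are excluded. The Fourier hypothesis is restrictive. For a random sign modulo an odd prime $p$ it never holds: the sum equals $2$ for $p=3$, and it is at least $p/2$ by Parseval's identity.

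Following \cite{Woo19,Gor24}, we call a random element of $\F_q$ \textit{$\varepsilon$-balanced} if it lies in each coset of each proper additive subgroup with probability at most $1-\varepsilon$. For prime $q$, this only says that no value has probability greater than $1-\varepsilon$. Our second main result is a universality theorem under this condition:

\begin{theorem}\label{thm:intro-rank}
Let $q$ be an odd prime power, let $n\ge2$, and let $\xi_1,\dots,\xi_{2n-1}$ be independent $\varepsilon$-balanced random elements of $\F_q$. Let $M_n$ be the associated Hankel or Toeplitz matrix. Then
\[
\sum_{k\ge0}\bigl|\PP[\corank M_n=k]-\lambda_q(k)\bigr|\le C\left(\frac{q^8(\log n)^4}{\varepsilon^7n}\right)^{1/3},
\]
where $C$ is an absolute constant.
\end{theorem}

We prove a more general statement, about the linear complexity of random sequences, in Theorem~\ref{thm:complexity}.

The entries in Theorem~\ref{thm:intro-rank} need not be identically distributed, and for fixed $q$ we may take $\varepsilon=n^{-\beta}$ for any $\beta<1/7$. The theorem proves Elkies's conjecture for square matrices over every prime field of odd order. The conjecture also covers characteristic $2$, matrices that are far from square, and some unbalanced measures on non-prime fields. We do not settle those cases; see Remark~\ref{rmk:two} for the obstacle in characteristic $2$.

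Theorem~\ref{thm:intro-rank} is also related to Wood's question \cite{Woo22} of how much dependence between entries is compatible with universality for cokernels. The Cohen--Lenstra distribution is known to persist for matrices with independent blocks \cite{Gor24}, for nearly symmetric matrices \cite{Gor26}, and for many patterns of fixed entries \cite{KLY24,Mes24,Raj26}. A Hankel matrix is far more dependent than these, and $\lambda_q$ is not the Cohen--Lenstra rank distribution. The theorem shows that $\lambda_q$ has a universality class of its own.

We use the random walk viewpoint of Gorokhovsky \cite{Gor24}. He encodes a random matrix with dependent entries by a time-inhomogeneous random walk on a finite group, each step of which may be confined to a proper subgroup. He shows that the walk becomes nearly uniform on the cosets of one subgroup $H$, passes to the quotient by $H$, and repeats. Our argument has a similar outline. The entries of a Hankel matrix are the coefficients of a polynomial, which is the endpoint of a walk whose steps lie in one-dimensional subspaces. We take $H$ to be the subgroup that changes the last entry, so that passing to the quotient forgets this entry.

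The difference is that in \cite{Gor24} each subgroup is used by many steps, whereas here it is used only once. The walk therefore does not become uniform on cosets of $H$, and we can only show that the rank fails to notice this. To do so we attach a lattice to each polynomial. If two polynomials have nearby lattices, then the rank near one of them agrees with the rank near the other, up to a small quadratic change of variables. This change of variables turns a step of the walk in a distant subgroup into a step in $H$. A counting argument shows that almost every path of the walk has a suitable neighbor at some time.

The comparison of two nearby lattices is a finite version of the drift arguments of Ratner \cite{Rat83} and Benoist and Quint \cite{BQ11}. In the language of lattices, Theorem~\ref{thm:intro-rank} is a function field relative of the equidistribution theorems for self-similar measures on the real line in \cite{SW19,KL23,BHZ24}. We do not use any of these results. Apart from textbook facts, our only outside input is Massey's theorem on linear recurrences, stated as Lemma~\ref{lem:massey}.

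\subsection{Notation and Terminology}

Throughout, $q$ is an odd prime power. We write $A=\F_q[T]$, and $V_t$ for the additive group of polynomials of degree less than $t$. Thus $V_1=\F_q$.

Let $K=\F_q((T^{-1}))$, with the ultrametric absolute value $|z|=q^{\deg z}$. We write $\OO=\{|z|\le1\}$ and $\mm^r=\{|z|\le q^{-r}\}$, and $\mm=\mm^1$. Every $z\in K$ is congruent modulo $\mm$ to a unique polynomial $[z]$, its \textit{polynomial part}. Elements of $K^2$ are column vectors $v=(v_1,v_2)$.

The \textit{linear complexity} of a sequence $a_1,\dots,a_N$ in $\F_q$ is the least $d\ge0$ for which there are $c_0,\dots,c_d\in\F_q$ with $c_d\ne0$ and
\[
\sum_{j=0}^d c_ja_{i+j}=0\qquad\text{for }1\le i\le N-d .
\]
It is at most $N$.

We write $\dtv$ for the total variation distance between two probability measures, or between the laws of two random variables. The letter $C$ denotes an absolute constant, which may change from line to line.

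\section{Random Walks}\label{sect:walks}

Fix $N\ge2$. We identify a sequence $a_1,\dots,a_N$ with the polynomial $z=\sum_{i=1}^Na_iT^{N-i}\in V_N$, and write $L(z)$ for its linear complexity. Adding a constant to $z$ changes only the last term of the sequence. In this section we prove that this has little effect on the law of $L$:

\begin{theorem}\label{thm:walk}
Let $b\in V_N$, and let $\psi_0,\dots,\psi_{N-1}\in A$ satisfy $\deg\psi_i=i$. Let $\xi_0,\dots,\xi_{N-1}$ be independent $\varepsilon$-balanced random elements of $\F_q$, and put
\[
X=b+\sum_{i=0}^{N-1}\xi_i\psi_i .
\]
Then for every $c\in\F_q$,
\[
\dtv\bigl(L(X+c),L(X)\bigr)\le C\left(\frac{q^8\log N}{\varepsilon^4N}\right)^{1/3}.
\]
\end{theorem}

We regard $X$ as a walk on $V_N$ which starts at $b$ and takes the steps $\xi_i\psi_i$ in order of decreasing degree. The step $\xi_i\psi_i$ lies in the subgroup $\F_q\psi_i$. Averaging the law of $X$ over translations by $H=\F_q$ gives its orthogonal projection onto the space of measures uniform on cosets of $H$, called $\mathcal M_H$ in \cite{Gor24}. So the theorem says that the law of $X$ and this projection have nearly the same pushforward under $L$.

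The following example shows that we cannot leave out the pushforward.

\begin{example}
Let $q$ be prime, $b=0$, and $\psi_i=T^i$, and let the $\xi_i$ be uniform signs. The constant term of $X$ is never zero, while that of $X+1$ is zero with probability $1/2$. Hence $\dtv(X+1,X)\ge1/2$ for every $N$.
\end{example}

The proof of Theorem~\ref{thm:walk} rests on the symmetries of $L$, which are best seen through lattices. This description of linear complexity is a form of its classical description by continued fractions (see \cite{Nie88}). For $z\in K$, put
\[
u(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad
\Lambda(z)=u(z)(T^NA\times A)=\{(T^NP+zQ,\,Q)\mid P,Q\in A\}.
\]
A \textit{lattice} is the $A$-span of a basis of $K^2$. For a lattice $\Lambda$, let
\[
\mathcal L(\Lambda)=\min\{\deg v_2\mid v\in\Lambda,\ |v_1|<|v_2|\}.
\]
Finally, let $\II$ be the group of matrices $g\in\SL_2(\OO)$ with $g_{12}\in\mm$.

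\begin{lemma}\label{lem:lattice}
Let $z=\sum_{i=1}^Na_iT^{N-i}\in V_N$.
\begin{enumerate}[label=(\arabic*)]
\item We have $L(z)=\mathcal L(\Lambda(z))$.
\item We have $\mathcal L(g\Lambda)=\mathcal L(\Lambda)$ for every lattice $\Lambda$ and every $g\in\II$.
\item There is $g\in\II$ such that $\Lambda(z)=g(T^{N-L(z)}A\times T^{L(z)}A)$.
\item If $N=2n-1$, then the Hankel matrix $(a_{i+j-1})_{i,j=1}^n$ has corank $|L(z)-n|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Q=\sum_{j=0}^dc_jT^j$ have degree $d$. For $1\le i\le N-d$, the coefficient of $T^{N-i}$ in $zQ$ is $\sum_jc_ja_{i+j}$. These coefficients all vanish exactly when $\deg(T^NP+zQ)<d$ for some $P\in A$.

(2) The diagonal entries of $g$ are units of $\OO$. So if $|v_1|<|v_2|$, then $|(gv)_1|<|v_2|=|(gv)_2|$. This gives $\mathcal L(g\Lambda)\le\mathcal L(\Lambda)$, and the same argument applies to $g^{-1}$.

(3) Define the degree of a nonzero $v\in A^2$ to be the larger of the degrees of its entries, and its leading vector to be the coefficient of $T^{\deg v}$ in $v$. Choose a basis $v,w$ of $\Lambda(z)\subseteq A^2$ with $\deg v+\deg w$ minimal and $\deg v\ge\deg w$. The two leading vectors are linearly independent, since otherwise we could lower $\deg v$ by subtracting a scalar multiple of $T^{\deg v-\deg w}w$.

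If the leading vector of $w$ has nonzero first entry, a subtraction of this kind makes the first entry of the leading vector of $v$ zero. Otherwise, we achieve the same thing by exchanging $v$ and $w$. Now the matrix $g$ with columns $T^{-\deg w}w$ and $T^{-\deg v}v$ lies in $\operatorname{GL}_2(\OO)$ and has $g_{12}\in\mm$. Any basis of $\Lambda(z)$ has determinant in $\F_q^\times T^N$. Hence $\deg v+\deg w=N$, and after rescaling $w$ we have $g\in\II$. Thus $\Lambda(z)=g(T^{N-d}A\times T^dA)$ with $d=\deg v$, and $d=L(z)$ by (1) and (2).

(4) The vector $(c_0,\dots,c_{n-1})$ is in the kernel exactly when the coefficients of $T^{N-1},\dots,T^{n-1}$ in $z\sum_jc_jT^j$ vanish. So the kernel is isomorphic to the intersection of $\Lambda(z)$ with
\[
\{v\in K^2\mid \deg v_1\le n-2,\ \deg v_2\le n-1\}.
\]
This set is preserved by $\II$. By (3), the intersection has dimension $\max\{0,L(z)-n\}+\max\{0,n-L(z)\}$.
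\end{proof}

We extend $L$ to all of $K$ by setting $L(z)=\mathcal L(\Lambda(z))$. Since $u(\mm)\subseteq\II$, part (2) shows that $L(z)=L([z])$.

Next we introduce a decreasing chain of subgroups of $\II$, which measures how close two lattices are. For $t\ge5$, let
\[
G_t=\{h\in\SL_2(K)\mid h_{11},h_{22}\in1+\mm^{t-2},\ \ h_{21}\in\mm^{2t-2},\ \ h_{12}\in\mm\}.
\]
This is a group. Indeed, closure under inversion follows from the adjugate formula, and closure under products follows from the ultrametric inequality. We say that $z,z'\in V_N$ are \textit{$t$-equivalent} if $\Lambda(z')\in G_t\Lambda(z)$. These equivalence relations become finer as $t$ increases. The next lemma says that they start out coarse, refine slowly, and eventually separate points.

\begin{lemma}\label{lem:classes}
\begin{enumerate}[label=(\arabic*)]
\item There are at most $(N+1)q^{24}$ classes for $5$-equivalence.
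\item For $t\ge6$, each class for $(t-1)$-equivalence is a union of at most $q^3$ classes for $t$-equivalence.
\item If $t\ge5$ and $2t-2>N$, then $t$-equivalent elements of $V_N$ are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{lem:lattice}(3), the lattices $\Lambda(z)$ with $z\in V_N$ lie in at most $N+1$ orbits of $\II$. The group $G_5$ contains the kernel of $\SL_2(\OO)\to\SL_2(\OO/\mm^8)$, so $[\II:G_5]\le q^{24}$.

(2) For $h,h'\in G_{t-1}$ we have
\[
(hh')_{11}-h_{11}h'_{11}\in\mm^{t-2},\qquad (hh')_{21}-h_{21}-h'_{21}\in\mm^{2t-2}.
\]
So $h\mapsto(h_{11},h_{21})$ induces a homomorphism from $G_{t-1}$ to
\[
(1+\mm^{t-3})/(1+\mm^{t-2})\times\mm^{2t-4}/\mm^{2t-2},
\]
a group of order $q^3$. Its kernel is $G_t$, because $h_{22}=(1+h_{12}h_{21})/h_{11}$.

(3) Suppose $\Lambda(z')=h\Lambda(z)$ with $h\in G_t$. Both lattices lie in $A^2$. Applying $h$ to $(T^N,0)$ gives $h_{21}T^N\in A\cap\mm$, so $h_{21}=0$. Applying $h$ to $(z,1)$ then gives $h_{22}\in A\cap(1+\mm)$, so $h_{22}=h_{11}=1$. Hence $(z+h_{12},1)\in\Lambda(z')$, that is, $z+h_{12}-z'\in T^NA$. This element has degree less than $N$, so it is zero, and $z-z'\in A\cap\mm=0$.
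\end{proof}

We now show that two points which separate at level $t$ see the same function $L$ around them, up to a quadratic correction of bounded size.

\begin{lemma}\label{lem:drift}
Let $t\ge6$, and suppose that $z,z'\in V_N$ are $(t-1)$-equivalent but not $t$-equivalent. Then there are $e,\gamma\in K$ and $r\in\{2,3\}$ with
\begin{equation}\label{eq:size}
\max\{|e|,\,q^{t-1}|\gamma|\}=q^{r-t}
\end{equation}
such that the polynomial $D(\sigma)=e\sigma-\gamma\sigma^2$ has the following properties for all $\sigma\in V_t$:
\begin{enumerate}[label=(\arabic*)]
\item $[D(\sigma)]\in V_3$, and $[D(\sigma+\zeta)]=[D(\sigma)]$ for all $\zeta\in V_{t-3}$;
\item $L(z'+\sigma)=L(z+\sigma+[D(\sigma)])$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Lambda(z')=h\Lambda(z)$ with $h\in G_{t-1}\setminus G_t$, and put $e=h_{22}-h_{11}$ and $\gamma=h_{21}$. Then $|e|\le q^{3-t}$ and $|\gamma|\le q^{4-2t}$, so the left side of \eqref{eq:size} is at most $q^{3-t}$. If $|\gamma|\ge q^{3-2t}$, it is at least $q^{2-t}$.

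Otherwise, write $h_{11}=1+\alpha$ and $h_{22}=1+\alpha'$. Since $h\notin G_t$, we have $\max\{|\alpha|,|\alpha'|\}=q^{3-t}$. The equation $\det h=1$ gives
\[
|\alpha+\alpha'|=|h_{12}\gamma-\alpha\alpha'|\le q^{6-2t}<q^{3-t}.
\]
As $q$ is odd, it follows that $|e|=|\alpha'-\alpha|=q^{3-t}$. This proves \eqref{eq:size}.

For $\sigma,\zeta\in V_t$ we have
\begin{equation}\label{eq:difference}
D(\sigma+\zeta)-D(\sigma)=(e-2\gamma\sigma)\zeta-\gamma\zeta^2,
\end{equation}
which has absolute value at most $q^{3-t}|\zeta|$. Together with $D(0)=0$, this gives (1).

For (2), put $\rho=h_{11}+\gamma\sigma$, so that $|\rho-1|\le q^{3-t}$. Multiplying out and using $\det h=1$, we find
\[
u(\sigma)h=\begin{pmatrix}\rho&0\\ \gamma&\rho^{-1}\end{pmatrix}u(\sigma^*),\qquad
\text{where}\quad\sigma^*=\frac{h_{12}+\sigma h_{22}}{\rho}=\sigma+\frac{h_{12}+D(\sigma)}{\rho}.
\]
The lower triangular factor lies in $\II$. Since $\Lambda(z'+\sigma)=u(\sigma)h\Lambda(z)$, Lemma~\ref{lem:lattice}(2) gives $L(z'+\sigma)=L(z+\sigma^*)$. Finally, $h_{12}\in\mm$ and $|D(\sigma)(\rho^{-1}-1)|\le q^{5-t}<1$, so $[\sigma^*]=\sigma+[D(\sigma)]$.
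\end{proof}

We now return to the walk of Theorem~\ref{thm:walk}. Each $z\in V_N$ can be written uniquely as $z=b+\sum_iz_i\psi_i$, and we call the $z_i\in\F_q$ its \textit{digits}. Put
\[
z_{<t}=\sum_{i<t}z_i\psi_i\in V_t,\qquad z_{\ge t}=z-z_{<t}.
\]
Thus $X_{\ge t}$ is the position of the walk when $t$ steps remain.

Fix a set $\mathcal E\subseteq\Z$. Let $F(y)$ be the indicator of $L(y)\in\mathcal E$, and define
\[
F_t(y)=\E[F(y+X_{<t})]\qquad(y\in K).
\]
For each fixed $s$, the random variable $F_t(X_{\ge t}+s)$ is the conditional expectation of $F(X+s)$ given $\xi_t,\dots,\xi_{N-1}$. It is therefore a martingale as $t$ decreases from $N$ to $0$.

Call $c\in\F_q$ a \textit{likely value} of $\xi_i$ if $\PP[\xi_i=c]\ge\varepsilon/q$. The remaining values have total probability less than $\varepsilon$. So the likely values do not all lie in one coset of a proper subgroup of $\F_q$. In particular, there are at least two of them. A \textit{likely move at $t$} is an element
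\[
w=c_1\psi_{t-1}+c_2\psi_{t-2}+c_3\psi_{t-3},
\]
where each $c_j$ is a likely value of $\xi_{t-j}$.

\begin{definition}
Fix $\delta>0$, and let $z\in V_N$ and $6\le t\le N$. We say that $z$ is \textit{stable at $t$} if
\[
|F_{t-3}(z_{\ge t}+w+s)-F_t(z_{\ge t}+s)|\le\delta
\]
for every likely move $w$ at $t$ and every $s\in V_3$. We say that $z$ is \textit{flat at $t$} if
\[
|F_t(z_{\ge t}+c)-F_t(z_{\ge t})|\le4q\delta\qquad\text{for all }c\in\F_q .
\]
\end{definition}

Stability says that the next three steps have little effect on our prediction of $F$. Flatness says that the prediction is nearly constant on a coset of $\F_q$, which is what we are trying to prove. Stability is easy to obtain, because a bounded martingale has bounded quadratic variation.

\begin{lemma}\label{lem:stable}
The expected number of $t\in\{6,\dots,N\}$ at which $X$ is not stable is at most $q^6\varepsilon^{-3}\delta^{-2}$.
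\end{lemma}
\begin{proof}
Let
\[
\Delta_t=\sum_{s\in V_3}\bigl(F_{t-3}(X_{\ge t-3}+s)-F_t(X_{\ge t}+s)\bigr)^2 .
\]
Martingale increments are orthogonal, and each increment contributes to at most three of the $\Delta_t$. Hence
\[
\sum_t\E[\Delta_t]\le3\sum_{s\in V_3}\operatorname{Var}F(X+s)\le q^3 .
\]
The difference $X_{\ge t-3}-X_{\ge t}$ is independent of $X_{\ge t}$ and equals any given likely move with probability at least $(\varepsilon/q)^3$. So if $X$ is not stable at $t$, then $\E[\Delta_t\mid X_{\ge t}]\ge(\varepsilon/q)^3\delta^2$. The lemma follows by summing over $t$.
\end{proof}

The following lemma is the main step. It converts insensitivity to the next few steps, at two neighboring points, into insensitivity to the very last step.

\begin{lemma}\label{lem:flat}
Let $6\le t\le N$, and let $z,z'\in V_N$ satisfy $z_{<t}=z'_{<t}$. Suppose that $z$ and $z'$ are $(t-1)$-equivalent but not $t$-equivalent, and that both are stable at $t$. Then $z$ is flat at $t$.
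\end{lemma}
\begin{proof}
Let $e,\gamma,r,D$ be as in Lemma~\ref{lem:drift}. For a likely move $w$ at $t$, put $D_w=[D(w-z_{<t})]\in V_3$.

Let $s\in V_3$ and $\zeta\in V_{t-3}$, and apply Lemma~\ref{lem:drift} with $\sigma=w-z_{<t}+s+\zeta$. Since $t\ge6$, we have $s+\zeta\in V_{t-3}$, so $[D(\sigma)]=D_w$. Using $z_{<t}=z'_{<t}$, we get
\[
F(z'_{\ge t}+w+s+\zeta)=F(z_{\ge t}+w+s+D_w+\zeta).
\]
Averaging over $\zeta$ with the law of $X_{<t-3}$ gives
\[
F_{t-3}(z'_{\ge t}+w+s)=F_{t-3}(z_{\ge t}+w+s+D_w).
\]
By the stability of $z$ and $z'$, it follows that
\[
|F_t(z'_{\ge t}+s)-F_t(z_{\ge t}+s+D_w)|\le2\delta .
\]
The first term does not depend on $w$. Comparing two likely moves $w$ and $w_0$, and replacing $s$ by $s-D_{w_0}$, we obtain
\begin{equation}\label{eq:invariant}
|F_t(z_{\ge t}+s+D_w-D_{w_0})-F_t(z_{\ge t}+s)|\le4\delta\qquad\text{for all }s\in V_3 .
\end{equation}

It remains to choose the moves so that the differences $D_w-D_{w_0}$ generate $\F_q$. Take two likely moves which differ only in the coefficient of $\psi_{t-1}$. The corresponding values of $e-2\gamma(w-z_{<t})$ differ by an element of absolute value $q^{t-1}|\gamma|$, since $q$ is odd. So for one of them, say $w_0=c_1\psi_{t-1}+c_2\psi_{t-2}+c_3\psi_{t-3}$, the element $\theta=e-2\gamma(w_0-z_{<t})$ satisfies $|\theta|\ge q^{t-1}|\gamma|$. The ultrametric inequality then gives $|e|\le|\theta|\le\max\{|e|,q^{t-1}|\gamma|\}$, so $|\theta|=q^{r-t}$ by \eqref{eq:size}. Consequently $\kappa=[\theta\psi_{t-r}]$ is a nonzero element of $\F_q$.

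For a likely value $c$ of $\xi_{t-r}$, let $w=w_0+\zeta$ with $\zeta=(c-c_r)\psi_{t-r}$. This is a likely move. By \eqref{eq:size} we have $|\gamma\zeta^2|\le q^{1-r}<1$, so \eqref{eq:difference} gives
\[
D_w-D_{w_0}=[\theta\zeta]=\kappa(c-c_r).
\]
The likely values do not lie in a coset of a proper subgroup, so these elements generate $\F_q$. Every element of $\F_q$ is then a sum of at most $q$ of them. Applying \eqref{eq:invariant} once for each summand shows that $z$ is flat at $t$.
\end{proof}

Lemma~\ref{lem:flat} restricts how the points that are never flat can branch: they can separate from one another only at times when one of them is unstable. So there are few such points. Put $t^*=\lfloor N/2\rfloor+2$, and assume $N\ge8$, so that $6\le t^*\le N$.

\begin{lemma}\label{lem:count}
Let $J\ge0$ be an integer, and fix the digits $z_i$ for $i<t^*$. There are at most
\[
(N+1)q^{24}(1+q^3N)^J
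\]
elements $z\in V_N$ with these digits which are flat at no $t\in\{6,\dots,t^*\}$ and are unstable at no more than $J$ such $t$.
\end{lemma}
\begin{proof}
Within each class for $(t-1)$-equivalence, label the classes for $t$-equivalence by distinct integers in $\{1,\dots,q^3\}$, using Lemma~\ref{lem:classes}(2). For each $z$ as in the statement, record the following:
\begin{itemize}
\item its class for $5$-equivalence;
\item the set of $t\in\{6,\dots,t^*\}$ at which it is unstable;
\item for each such $t$, the label of its class for $t$-equivalence.
\end{itemize}
By Lemma~\ref{lem:classes}(1), the number of possible records is at most the stated bound. It suffices to show that the record determines $z$.

Suppose that $z$ and $z'$ have the same record. We show by induction that they are $t$-equivalent for $5\le t\le t^*$. This holds for $t=5$. Suppose that it holds for $t-1$. If both points are unstable at $t$, then their labels agree, so they are $t$-equivalent. Otherwise both are stable at $t$. Since $z_{<t}=z'_{<t}$ and $z$ is not flat at $t$, Lemma~\ref{lem:flat} again shows that they are $t$-equivalent.

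Finally, $2t^*-2>N$, so $z=z'$ by Lemma~\ref{lem:classes}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Put $\eta=(q^8\log N/(\varepsilon^4N))^{1/3}$. By enlarging $C$, we may assume that $\eta\le1$ and that $N$ exceeds a large absolute constant. Then $q\le N^{1/8}$ and $\varepsilon\ge N^{-1/4}$. Take
\[
\delta=\eta/q,\qquad J=\left\lfloor\frac{\varepsilon N}{8\log N}\right\rfloor .
\]
By Lemma~\ref{lem:stable} and Markov's inequality, the probability that $X$ is unstable at more than $J$ times is at most
\[
\frac{q^6}{\varepsilon^3\delta^2(J+1)}\le\frac{8q^8\log N}{\varepsilon^4N\eta^2}=8\eta .
\]
The bound in Lemma~\ref{lem:count} is at most $N^{5+2J}\le N^5\exp(\varepsilon N/4)$. Conditionally on the digits $\xi_i$ with $i<t^*$, the walk ends at any given point with probability at most $(1-\varepsilon)^{N-t^*}\le\exp(2-\varepsilon N/2)$. Since $\varepsilon N\ge N^{3/4}$ and $N$ is large,
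\[
\PP[X\text{ is flat at no }t]\le8\eta+N^5\exp(2-\varepsilon N/4)\le9\eta .
\]

Now fix $c\in\F_q$, and consider the martingale
\[
Y_t=F_t(X_{\ge t}+c)-F_t(X_{\ge t}),\qquad t=N,N-1,\dots,0,
\]
which is bounded by $1$ in absolute value. Let $\tau$ be the largest $t$ at which $X$ is flat, with $\tau=0$ if there is none. Flatness at $t$ depends only on $X_{\ge t}$, so $\tau$ is a stopping time. By optional stopping,
\[
\bigl|\PP[L(X+c)\in\mathcal E]-\PP[L(X)\in\mathcal E]\bigr|=|\E[Y_0]|=|\E[Y_\tau]|\le4q\delta+9\eta=13\eta .
\]
As $\mathcal E$ was arbitrary, the theorem follows.
\end{proof}

\begin{remark}\label{rmk:two}
We used that $q$ is odd to prove \eqref{eq:size} and to choose $w_0$ in Lemma~\ref{lem:flat}. In characteristic $2$ the term $2\gamma\sigma$ in \eqref{eq:difference} vanishes. If also $e=0$, the available translations are $\gamma\zeta^2$, whose degrees all have the same parity, and they need not include any constant. We do not know whether Theorem~\ref{thm:walk} holds for even $q$.
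\end{remark}

\section{Universality for Toeplitz and Hankel Matrices}\label{sect:universality}

We now deduce Theorems~\ref{thm:intro-singular} and~\ref{thm:intro-rank}. Theorem~\ref{thm:walk} allows us to replace the last term of a sequence by a uniform one. We then forget that term and apply the theorem again to the shorter sequence. This resembles the induction along a chain of quotients in \cite[Theorem 2.1]{Gor24}; our chain is $V_N\twoheadrightarrow V_{N-1}\twoheadrightarrow\cdots$.

To include symmetric Toeplitz matrices, we work with the following class of sequences.

\begin{definition}
A random sequence $a_1,\dots,a_N$ in $\F_q$ is \textit{$\varepsilon$-triangular} if
\[
a_i=b_i+\sum_{j\le i}\theta_{ij}\xi_j\qquad(1\le i\le N),
\]
where the $b_i$ and $\theta_{ij}$ are fixed elements of $\F_q$, each $\theta_{ii}$ is nonzero, and $\xi_1,\dots,\xi_N$ are independent and $\varepsilon$-balanced.
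\end{definition}

An initial segment of an $\varepsilon$-triangular sequence is again $\varepsilon$-triangular. We write $L_m$ for the linear complexity of $a_1,\dots,a_m$, with $L_0=0$, and we put $S_m=2L_m-m$. Define
\[
\pi(s)=\begin{cases}(1-q^{-1})\,q^{s}&\text{if }s\le0,\\(1-q^{-1})\,q^{1-s}&\text{if }s\ge1.\end{cases}
\]
Let $\pi_m$ be the restriction of $\pi$ to the integers congruent to $m$ modulo $2$. Summing geometric series shows that $\pi_m$ is a probability measure. The main result of this section is the following.

\begin{theorem}\label{thm:complexity}
Let $N\ge2$, and let $\nu_N$ be the law of $S_N$ for an $\varepsilon$-triangular sequence $a_1,\dots,a_N$. Then
\[
\dtv(\nu_N,\pi_N)\le C\left(\frac{q^8(\log N)^4}{\varepsilon^7N}\right)^{1/3}.
\]
\end{theorem}

\subsection{Adding one term}

The effect of one more term on the linear complexity is described by the theorem underlying the Berlekamp--Massey algorithm.

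\begin{lemma}[Massey \cite{Mas69}]\label{lem:massey}
For any $a_1,\dots,a_{m-1}\in\F_q$ there is a value $a^*\in\F_q$ such that $L_m=L_{m-1}$ if $a_m=a^*$, and $L_m=\max\{L_{m-1},m-L_{m-1}\}$ if $a_m\ne a^*$.
\end{lemma}

Here $a^*$ is the value predicted by a shortest recurrence for $a_1,\dots,a_{m-1}$. In terms of $S_m$, the lemma says that
\begin{equation}\label{eq:step}
S_m=\begin{cases}S_{m-1}-1&\text{if }a_m=a^*,\\|S_{m-1}-1|&\text{otherwise.}\end{cases}
\end{equation}
Let $\mathsf P$ be the Markov kernel on $\Z$ which sends $s$ to $s-1$ with probability $1/q$ and to $|s-1|$ with probability $1-1/q$. For the rest of this subsection and the next, fix an $\varepsilon$-triangular sequence, and let $\nu_m$ be the law of $S_m$.

\begin{lemma}\label{lem:one-step}
For $2\le m\le N$, we have
\[
\dtv(\nu_m,\nu_{m-1}\mathsf P)\le C\left(\frac{q^8\log m}{\varepsilon^4m}\right)^{1/3}.
\]
\end{lemma}
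\begin{proof}
The polynomial $X=\sum_{i=1}^ma_iT^{m-i}$ can be written as
\[
X=\sum_{i=1}^mb_iT^{m-i}+\sum_{j=1}^m\xi_j\psi_{m-j},\qquad\text{where}\quad\psi_{m-j}=\sum_{i=j}^m\theta_{ij}T^{m-i}
\]
has degree $m-j$. So Theorem~\ref{thm:walk} applies to $X$, with $m$ in place of $N$. Let $U$ be uniform in $\F_q$ and independent of $X$. The last term of $X+U$ is uniform and independent of the earlier terms, so by \eqref{eq:step} the law of $2L(X+U)-m$ is $\nu_{m-1}\mathsf P$. The lemma follows by averaging Theorem~\ref{thm:walk} over $c=U$.
\end{proof}

We also need a rough bound on the tails of $S_m$.

\begin{lemma}\label{lem:tail}
For $0\le m\le N$ and every integer $k\ge0$, we have $\PP[|S_m|>k]\le2\varepsilon^{-2}\exp(-\varepsilon k)$.
\end{lemma}
\begin{proof}
Given the earlier terms, each term equals its predicted value with probability at most $1-\varepsilon$. By \eqref{eq:step}, the event $S_m=-i$ with $i\ge0$ requires each of the last $i$ terms to equal its predicted value. Hence $\PP[S_m=-i]\le(1-\varepsilon)^i$.

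Now suppose $S_m=i\ge1$, and let $m-j-1$ be the last earlier time at which $S$ was at most $0$. By \eqref{eq:step}, we have $S_{m-j}=i+j$ and $S_{m-j-1}=1-i-j$. Therefore
\[
\PP[S_m=i]\le\sum_{j\ge0}(1-\varepsilon)^{i+j-1}=\varepsilon^{-1}(1-\varepsilon)^{i-1}.
\]
Summing both bounds over $i>k$ gives the lemma.
\end{proof}

\subsection{Computing the limit}

The chain $\mathsf P$ forgets its starting point quickly, apart from its parity.

\begin{lemma}\label{lem:chain}
Let $k\ge1$ and $|s|\le k$. Then $\dtv(\mathsf P^{4k}(s,\cdot),\pi_s)\le2q^{-k}$.
\end{lemma}
\begin{proof}
Direct substitution shows that
\begin{gather*}
\pi(s')=q^{-1}\pi(s'+1)\quad(s'<0),\qquad\pi(0)=\pi(1),\\
\pi(s')=\pi(s'+1)+(1-q^{-1})\pi(1-s')\quad(s'\ge1).
\end{gather*}
These are the equations $\pi\mathsf P=\pi$. By induction on $m$, they imply that $\mathsf P^m(0,\cdot)$ agrees with $\pi_m$ on $\{-m+1,\dots,m\}$ and puts its remaining mass $q^{-m}$ at $-m$. Thus $\dtv(\mathsf P^m(0,\cdot),\pi_m)\le q^{-m}$.

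Started from $s\ge0$, the chain reaches $0$ after $s$ steps. Started from $s<0$, it takes some number $j$ of downward steps, jumps to $1+|s|+j$, and then descends to $0$. This takes $|s|+2j+2$ steps in all, and $\PP[j\ge k]=q^{-k}$. So, except with probability $q^{-k}$, the chain reaches $0$ within $3k$ steps, and at least $k$ steps remain. The lemma follows from the strong Markov property and the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complexity}]
We may assume that $N$ is large and that $q^8(\log N)^4\le\varepsilon^7N$, since otherwise the bound is trivial. In particular, $\varepsilon^{-1}\le N^{1/7}$. Let $k=\lceil2\varepsilon^{-1}\log N\rceil$, so that $4k\le N/2$.

A Markov kernel does not increase total variation distance. So Lemma~\ref{lem:one-step}, applied for $N-4k<m\le N$, gives
\[
\dtv(\nu_N,\nu_{N-4k}\mathsf P^{4k})\le Ck\left(\frac{q^8\log N}{\varepsilon^4N}\right)^{1/3}\le C\left(\frac{q^8(\log N)^4}{\varepsilon^7N}\right)^{1/3}.
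\]
The measure $\nu_{N-4k}$ is supported on integers congruent to $N$ modulo $2$. By Lemmas~\ref{lem:tail} and~\ref{lem:chain},
\[
\dtv(\nu_{N-4k}\mathsf P^{4k},\pi_N)\le2\varepsilon^{-2}\exp(-\varepsilon k)+2q^{-k}\le4/N .
\]
Adding the two estimates proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-rank}]
Reversing the columns of a Toeplitz matrix gives a Hankel matrix, so it suffices to treat the Hankel case. Take $N=2n-1$ and $a_i=\xi_i$. By Lemma~\ref{lem:lattice}(4), the corank is $|S_N-1|/2$. Under $\pi_N$, this quantity equals $0$ with probability $\pi(1)=\lambda_q(0)$, and it equals $k\ge1$ with probability
\[
\pi(2k+1)+\pi(1-2k)=(1-q^{-1})(q^{-2k}+q^{1-2k})=\lambda_q(k).
\]
The theorem now follows from Theorem~\ref{thm:complexity}.
\end{proof}

The same proof applies to the Hankel matrix of any $\varepsilon$-triangular sequence $a_1,\dots,a_{2n-1}$. In particular, for $n\ge2$ we have
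\begin{equation}\label{eq:singular}
\PP\bigl[\det(a_{i+j-1})_{i,j=1}^n=0\bigr]\le\frac1q+C\left(\frac{q^8(\log n)^4}{\varepsilon^7n}\right)^{1/3}.
\end{equation}

\subsection{Symmetric matrices and proof of Theorem~\ref{thm:intro-singular}}

A symmetric Toeplitz matrix splits into two Hankel matrices by the classical substitution that relates orthogonal polynomials on the circle to those on an interval. We record the form we need. It is convenient here to number the entries from $0$.

\begin{lemma}\label{lem:symmetric}
Let $n\ge4$, and let $\xi_0,\dots,\xi_{n-1}$ be independent $\varepsilon$-balanced random elements of $\F_q$. Then $(\xi_{|i-j|})_{i,j=1}^n$ is congruent to the direct sum of two Hankel matrices, of sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$. For each of them there is $d\in\{0,1,2\}$ such that its sequence of entries is $\varepsilon$-triangular conditionally on the $\xi_i$ with $i<d$.
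\end{lemma}
\begin{proof}
Let $\varphi$ be the linear functional on the span of $\{y^i\mid |i|<n\}$ given by $\varphi(y^i)=\xi_{|i|}$. Our matrix is the Gram matrix of the bilinear form
\[
\langle P,Q\rangle=\varphi\bigl(P(y)Q(y^{-1})\bigr)
\]
on polynomials in $y$ of degree less than $n$. The involution $P(y)\mapsto y^{n-1}P(y^{-1})$ preserves this form. Since $q$ is odd, the space is the orthogonal direct sum of its two eigenspaces.

Each eigenspace has a basis of the form
\[
\omega(y)\,y^{m-1}(y+y^{-1})^i,\qquad0\le i<m .
\]
For even $n$, the pairs $(\omega,m)$ are $(1+y,n/2)$ and $(1-y,n/2)$. For odd $n$, they are $(1,(n+1)/2)$ and $(1-y^2,(n-1)/2)$. In each case $d=\deg\omega$ satisfies $2m-2+d=n-1$. In this basis the Gram matrix is the $m\times m$ Hankel matrix with entries
\[
a_{k+1}=\varphi\bigl(\omega(y)\,\omega(y^{-1})\,(y+y^{-1})^k\bigr),\qquad0\le k\le2m-2 .
\]
The argument of $\varphi$ is a symmetric Laurent polynomial with leading term $\pm y^{k+d}$. So for $k+d>0$, the entry $a_{k+1}$ is $\pm2\xi_{k+d}$ plus a fixed linear combination of the $\xi_i$ with $i<k+d$. For $k+d=0$, it is $\xi_0$. The lemma follows.
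\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-singular}]
Since $\xi$ is nonconstant, there are distinct integers $x,x'$ and some $\varepsilon>0$ such that $\PP[\xi=x]\ge\varepsilon$ and $\PP[\xi=x']\ge\varepsilon$. For every prime $p>|x-x'|$, the reduction of $\xi$ modulo $p$ is $\varepsilon$-balanced.

By enlarging $C_\xi$, we may assume that $n$ is large. Bertrand's postulate then gives an odd prime $p>|x-x'|$ with $n^{1/11}\le p\le2n^{1/11}$. If $\det M_n=0$, then $M_n$ is singular modulo $p$. In the Hankel and Toeplitz cases, we apply \eqref{eq:singular} with $q=p$. In the symmetric case, we apply it conditionally to each of the two summands in Lemma~\ref{lem:symmetric}. In every case we obtain
\[
\PP[\det M_n=0]\le\frac2p+C\left(\frac{p^8(\log n)^4}{\varepsilon^7n}\right)^{1/3}\le C\varepsilon^{-7/3}n^{-1/11}(\log n)^{4/3},
\]
which is at most $C_\xi\,n^{-1/12}$.
\end{proof}

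\end{document}
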